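\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\kk}{\mathbf k}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}

\title{Values of nonnegative polynomials in two variables,\\ and the Fueter--P\'olya conjecture in odd degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a polynomial $f\in\Q[x,y]$ that is bounded below on $\R^2$ takes only $O(X/\sqrt{\log X})$ values up to $X$ on $\Z^2$. For such polynomials this answers, in every degree, a question of Stanley and a question of Lew and Poonen. We also prove that no polynomial of odd degree is a bijection $\N^2\to\N$, and that Cantor's two polynomials are the only such bijections that are bounded below on the real quadrant. The general problems are reduced to a restricted class of polynomials, which remains open. The proof uses the determinant method. Its critical case is resolved by building the modulus from primes with biased Frobenius trace, an idea taken from work of Wang and Zhang on sums of three prime cubes.
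\end{abstract}

\section{Introduction}

Let $\N=\{0,1,2,\dots\}$. For $f\in\Q[x,y]$, put $R_f(X)=\#(f(\Z^2)\cap[-X,X])$. We consider two problems.

\paragraph{Representing the nonnegative integers.}
Lew \cite{Lew} and Poonen \cite{Po} asked whether some $f\in\Q[x,y]$ has $f(\Z^2)=\N$. Stanley \cite{St} asked whether $f(\Z^2)\subseteq\N$ forces $R_f(X)\ll X/\sqrt{\log X}$, the order attained by $x^2+y^2$. Degree two is classical. Xiao and Yamagishi \cite{XY} answered the first question negatively for quartics and proved Stanley's bound for irreducible quartics. A preprint of Xiao \cite{X} states both conclusions for sextics. We know of no result covering any higher even degree, even for polynomials that are nonnegative on $\R^2$.

\paragraph{Packing polynomials.}
A \emph{packing polynomial} is a polynomial that maps $\N^2$ bijectively onto $\N$. Its coefficients are necessarily rational. Fueter and P\'olya \cite{FP} proved in 1923 that the only quadratic ones are Cantor's polynomials
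\[
\tfrac12(x+y)(x+y+1)+x,\qquad \tfrac12(x+y)(x+y+1)+y.
\]
The Fueter--P\'olya conjecture says that there are no others in any degree. Lew and Rosenberg \cite{LR} excluded degrees three and four in 1978. Higher degrees have remained open; see \cite{Na}.

\paragraph{Results.}
Two polynomials are \emph{equivalent} if they differ by a polynomial automorphism of the plane over $\Q$. Call $f$ \emph{irreducible at infinity} if it is irreducible over $\Q$ and the places at infinity of $f=0$ are all conjugate over $\Q$. Let $\Omega$ be $\R^2$ or $[0,\infty)^2$. Call $f$ \emph{regular on $\Omega$} if \emph{at least one} of the following holds.
\begin{itemize}
\item[(a)] $f$ is bounded below on $\Omega$.
\item[(b)] For some $c\in\Q$, the polynomial $f-c$ is not irreducible at infinity.
\item[(c)] The leading form of $f$ is not a constant times an even power of a linear or quadratic form.
\end{itemize}
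We write $\E(X)=\exp(-c\sqrt{\log X}/\log\log X)$, where $c>0$ may change from line to line. All constants may depend on $f$.

\begin{theorem}\label{A}
Let $f\in\Q[x,y]$ be bounded below on $\R^2$, or more generally be bounded below on $\Z^2$ and regular on $\R^2$. Then
\[
R_f(X)\ll X/\sqrt{\log X},
\]
and in particular $f(\Z^2)\ne\N$. Moreover $R_f(X)\ll X\E(X)$, unless $f$ is equivalent to a positive definite quadratic form plus a constant.
\end{theorem}

\begin{theorem}\label{B}
Cantor's polynomials are the only packing polynomials that are regular on $[0,\infty)^2$. In particular, there is no packing polynomial of odd degree, and Cantor's are the only ones bounded below on the real quadrant.
\end{theorem}

We do not settle the problems for polynomials that fail all of (a), (b) and (c). An example, pointed out by Tao \cite{Po}, is $(x^2-y^3-y)^4-y$. Even deciding whether it is bounded below on $\Z^2$ is a problem of the type of Hall's conjecture.

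\paragraph{Method.}
The region $|f|\le X$ can have long thin cusps, even when $f\ge0$. Sections \ref{discs} and \ref{structure} show that the determinant method saves a power of $X$ in the cusps we need, except for one family $f=g^2+A$, of which $(y^2-x^3)^2+x$ is a member. There we must count points on about $X^{1/2}$ curves, and the Bombieri--Pila bound allows $X^{1/2+\eps}$ points on each.

For this family we use the idea of Wang and Zhang \cite{WZ}. A Frobenius trace of order $\sqrt\ell$ changes a local density by a factor $1\pm c/\sqrt\ell$. The product of these factors over suitably chosen primes $\ell\ll\log X$ outweighs every power of $\log X$. They use an excess of points on the Fermat cubic to produce many representations. We use a deficit of points on each of our curves to reduce the number of residue classes in the determinant method. Other ways to exploit positive genus in that method are in \cite{EV,HV}.

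\section{Tools}

A \emph{coordinate} is a polynomial equivalent to $x$. A \emph{line} is a curve parametrized by $x(z),y(z)\in\Q[z]$ with $\Q[x(z),y(z)]=\Q[z]$. It is a \emph{section} of $f$ if it has such a parametrization with $f(x(z),y(z))=z$. We call $f$ \emph{composite} if $f=F(u)$ with $u\in\Q[x,y]$, $F\in\Q[t]$ and $\deg F\ge2$. In that case $R_f(X)\ll X^{1/2}$.

We use the following known results.
\begin{itemize}
\item[(T1)] (Salberger \cite{Sa}; see \cite[Theorem 1.1]{BV} with $q=1$.) Let $F\in\Z[x_1,x_2,x_3]$ be absolutely irreducible, and let $B_1,B_2,B_3\ge2$ have maximum $B$ and minimum $B'$. Let $W$ be the largest value at $(B_1,B_2,B_3)$ of a monomial occurring in $F$, and put $V=\exp\sqrt{\prod_i\log B_i/\log W}$. All but $O(B^\eps V^2)$ integer zeros of $F$ with $|x_i|\le B_i$ are zeros of one of $O(B^\eps V)$ polynomials coprime to $F$, each of degree $O(\log B/\log B')$. The constants depend only on $\eps$ and $\deg F$.

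\item[(T2)] (Heath-Brown \cite[Theorems 15 and 4]{HB}.) Let $F\in\Z[x_1,x_2]$ be primitive and absolutely irreducible, and define $B,W$ in the same way. Then $F$ has $O(B^\eps\exp(\log B_1\log B_2/\log W))$ integer zeros in the box. Also, either it has $O(1)$ such zeros or its coefficients are at most $B^{O(1)}$. The constants depend only on $\eps$ and $\deg F$.

\item[(T3)] (Hilbert irreducibility \cite[\S9.7]{Se}.) A function of degree at least two on a fixed geometrically irreducible curve over $\Q$ takes $O(X^{1/2})$ integer values in $[-X,X]$ at rational points.

\item[(T4)] (Subspace theorem \cite{Schm}.) If $L_1,\dots,L_s$ are independent linear forms in $s$ variables with algebraic coefficients and $\eps>0$, then the nonzero $v\in\Z^s$ with $\prod|L_i(v)|\le|v|^{-\eps}$ lie in finitely many proper rational subspaces.

\item[(T5)] The equation of a line is a coordinate, and if $x(z),y(z)$ are both nonconstant then one of their degrees divides the other \cite{AM}. A polynomial automorphism of $\C^2$ of finite order is conjugate to a linear one \cite{Ka}. Two algebraically dependent elements of $\Q[x,y]$ lie in $\Q[u]$ for some $u\in\Q[x,y]$ \cite[Chapter 1]{Schi}.

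\item[(T6)] (Bernays \cite{Be}.) If $f$ is a binary quadratic form irreducible over $\Q$, then $R_f(X)\ll X/\sqrt{\log X}$.
\end{itemize}

\begin{lemma}\label{curves}
Let $\Gamma$ be an irreducible plane curve over $\Q$ that is not a section of $f$. Then $f$ takes $O_\Gamma(X^{1/2})$ values in $[-X,X]$ on $\Gamma(\Z)$. If $\deg\Gamma=O(1)$ and only points of size $X^{O(1)}$ are counted, it takes $O(X^{1/2+\eps})$ such values, uniformly in $\Gamma$.
\end{lemma}

\begin{proof}
We may assume that $f\in\Z[x,y]$, that $\Gamma$ is geometrically irreducible, and that $z=f|_\Gamma$ has degree $e\ge1$.

If $e\ge2$, the first claim is (T3). For the second, choose an integer $j=O(1)$ such that $z$ and $u=x+jy$ generate $\Q(\Gamma)$. Their irreducible relation has degree $e$ in $u$, so (T2) gives $O(X^{1/e+\eps})$.

If $e=1$, then $x$ or $y$ equals $a(z)/b(z)$ with $a,b\in\Z[z]$ coprime and $b$ nonconstant. At an integer point, $b(z)$ divides the nonzero resultant of $a$ and $b$. Both claims follow from the divisor bound and the last assertion of (T2).
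\end{proof}

\section{Discs at infinity}\label{discs}

Let $\kk=\Q((1/x))$. View its algebraic closure $\bar\kk$ as a field of Puiseux series in $1/x$ with coefficients in $\bar\Q\subset\C$. Write $\deg$ for the leading exponent of $x$. It is invariant under $G=\mathrm{Gal}(\bar\kk/\kk)$.

For $\phi\in\bar\kk$ with $\deg\phi\le1$ and for real $\theta\le1$, consider the disc
\[
D=D(\phi,\theta)=\{\psi\in\bar\kk:\deg(\psi-\phi)\le\theta\}.
\]
Let $n(D)$ be the number of its $G$-conjugates, which are pairwise disjoint. Every $\psi\in D$ has $[\kk(\psi):\kk]\ge n(D)$. Equality holds for the mean of those conjugates of $\phi$ that lie in $D$.

For $P=c\prod_\chi(y-\chi)\in\bar\kk[y]$, put
\[
\deg_DP=\deg c+\sum_\chi\max(\theta,\deg(\phi-\chi)).
\]
This is the leading exponent of $x$ in $P(\phi+\xi x^\theta)$, where $\xi$ is an indeterminate. The leading coefficient is a polynomial in $\xi$, which we call the \emph{residual polynomial}. Its degree is the number of roots of $P$ in $D$. For $\psi\in D$ we have $\deg P(\psi)\le\deg_DP$, with equality if $P$ has no root in $D$.

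For real $\theta$, let $\alpha(\theta)$ be the mean of $\max(\theta,\deg(\phi'-\phi))$ over the conjugates $\phi'$ of $\phi$. This is a Galois average of the skewness of Favre and Jonsson \cite{FJ}. It is continuous and strictly increasing, $\alpha(1)=1$, and it tends to $-\infty$ with $\theta$. It depends only on the disc, so we also write $\alpha(D)$.

If $P$ has coefficients in $\kk$, then
\begin{equation}\label{avg}
\deg_DP=\deg c+\sum_\chi\alpha(\max(\theta,\theta_\chi))\ \ge\ \deg c+\alpha(D)\deg_yP,
\end{equation}
where $\theta_\chi=\min_{\phi'}\deg(\phi'-\chi)$. Indeed, $\deg_DP$ is unchanged when $\phi$ is replaced by a conjugate $\phi'$. If $\phi''$ is a conjugate nearest to $\chi$, then $\deg(\phi'-\chi)=\max(\theta_\chi,\deg(\phi'-\phi''))$. Averaging over $\phi'$ gives \eqref{avg}. In particular, the minimal polynomial $Q$ of any element of $D$ has $\deg_DQ=\alpha(D)\deg_yQ$.

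\subsection{Auxiliary polynomials}

\begin{lemma}\label{dim}
Let $K$ be a number field and $a<1$. Suppose that $Q\in K((1/x))[y]$ is monic of degree $n$, that its roots have $\deg\le1$, and that $\deg_DQ\le an$. For $u\ge0$, the condition $\deg_DP\le N-u$ has codimension at most
\[
\frac{u^2}{2(1-a)}+O(u+1)
\]
among the $P\in K[x,y]$ of total degree at most $N$.
\end{lemma}

\begin{proof}
Give $x^iy^j$ the weight $i+j$, which is an upper bound for its $\deg_D$. All terms of $Q$ have weight at most $n$. Division therefore gives $P=\sum_jP_jQ^j$, where $\deg_yP_j<n$ and the terms of $P_j$ have weight at most $N-jn$. It suffices to make the terms of $P_j$ of weight greater than $N-u-jna$ vanish. There are $n$ monomials of each weight, so this imposes at most $n\sum_{j\ge0}\max(0,u+1-jn(1-a))$ linear conditions.
\end{proof}

Part (i) of the next lemma is a form of Runge's method. Part (iii) is a filtration argument in the style of Corvaja and Zannier \cite{CZ}.

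\begin{lemma}\label{aux}
Let $\alpha=\alpha(D)$.
\begin{itemize}
\item[(i)] If $\alpha<0$, some nonzero $P\in\Z[x,y]$ has $\deg_DP<0$.
\item[(ii)] If $\alpha>0$ and $\eps>0$, there are $M\ge1$ and $P\in\Z[x,y]$, of total degree at least $M/(\alpha+\eps)$, with $\deg_DP\le M$.
\item[(iii)] If Lemma \ref{dim} applies with $a<-5/4$, then for large $N$ the polynomials of degree at most $N$ over $K$ have a basis $(P_j)$ with $\sum_j\deg_DP_j<0$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i) and (ii), apply Lemma \ref{dim} to the minimal polynomial of $\phi$, with $K=\Q$ and $a=\alpha$. For (i), take $u=N+1$ with $N$ large.

In (ii) we may take $P=x$ if $\alpha=1$. Otherwise take $M$ large, $N=\lfloor M/\alpha\rfloor$ and $u=N-M$. The space $\{P:\deg_DP\le M\}$ then has dimension at least $M^2/(2\alpha)-O(M)$. By \eqref{avg}, a member of $y$-degree $j$ has leading coefficient of degree at most $M-j\alpha$. So, for fixed $0<\eta<1$, the members of $y$-degree at most $(1-\eta)M/\alpha$ form a space of dimension at most
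\[
\sum_{0\le j\le(1-\eta)M/\alpha}(M-j\alpha+1)=(1-\eta^2)\frac{M^2}{2\alpha}+O(M).
\]
Some member therefore has larger $y$-degree. Take $\eta$ small.

For (iii), choose a basis adapted to the filtration by $\deg_D$. Then
\[
\sum_j(N-\deg_DP_j)=\int_0^\infty\dim\{P:\deg_DP\le N-u\}\,du\ge\frac{\sqrt{1-a}}3N^3-O(N^2).
\]
On the other hand $\sum_jN=N^3/2+O(N^2)$, and $\sqrt{1-a}>3/2$.
\end{proof}

\subsection{Types of integer points}

Let $f$ have degree $d\ge3$. Call $f$ \emph{normalized} if it is monic of degree $d$ in $y$. This can be arranged by a linear change of variables and multiplication by a constant. Then $f=\prod_{j=1}^d(y-\phi_j)$, where $\deg\phi_j\le1$ and the series $\phi_j$ converge for large $x$. Such an $f$ is irreducible at infinity exactly when it is irreducible over $\kk$.

Consider integer points with $|f|\le X$. If $C$ is large, those with $|x|\le C$ or $|y|>C|x|$ number $O(X^{2/d})$, and we discard them. By the symmetry $x\mapsto-x$, we may assume $x>C$. We give such a point the \emph{type} $(\phi,\theta)$, where $\phi$ is a root of $f$ with $\phi(x)$ nearest to $y$, and
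\[
\theta=\min\Bigl(1,\frac{\log|y-\phi(x)|}{\log x}\Bigr)\in[-\infty,1].
\]
For fixed $\phi$, put $h(\theta)=\deg_{D(\phi,\theta)}f$. This function is continuous and increasing. Since $|y-\phi_j(x)|\asymp\max(|y-\phi(x)|,|\phi(x)-\phi_j(x)|)$, we have
\begin{equation}\label{size}
|f(x,y)|\asymp x^{h(\theta)}.
\end{equation}
For a fixed $P\in\bar\Q[x,y]$ and a fixed disc $D=D(\phi,\theta')$, Taylor expansion about $\phi(x)$ gives
\begin{equation}\label{upper}
P(x,y)\ll x^{\deg_DP}\qquad\text{whenever }\theta\le\theta'.
\end{equation}

\begin{proposition}\label{sub}
Let $I\subset(-\infty,1]$ be a compact interval on which $h>2\sqrt{\max(\alpha,0)}$. There is $\delta>0$ such that, outside $O(X^{1/2})$ sections of degree $O(1)$, the points of type $(\phi,\theta)$ with $\theta\in I$ give $O(X^{1-\delta})$ values of $f$ in $[-X,X]$.
\end{proposition}

\begin{proof}
After subdividing $I$, we may assume that $I\subseteq[\theta',\theta'']$, where $\theta''\le1$, $\alpha(\theta'')>0$ and $h(\theta')>2\sqrt{\alpha(\theta'')}$. By \eqref{size}, the points satisfy $x,y\ll T=X^{1/h(\theta')}$. Take $P,M$ from Lemma \ref{aux}(ii) for $D(\phi,\theta'')$. Then $P(x,y)\ll T^M$ by \eqref{upper}.

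Apply (T1) to $z-P(x,y)$, with box sides of order $T,T,T^M$. If $\eps$ is small, then
\[
B^\eps V\ll X^{1/2-2\delta}
\]
for some $\delta>0$, because $\sqrt{\alpha(\theta'')}/h(\theta')<1/2$. So all but $O(X^{1-4\delta})$ of the points lie on $O(X^{1/2-2\delta})$ irreducible curves of bounded degree. Apply Lemma \ref{curves} to those that are not sections.
\end{proof}

\section{Where the inequality $h>2\sqrt\alpha$ can fail}\label{structure}

In this section and the next, $f$ is normalized and not composite, and its degree $d\ge3$ is minimal in its equivalence class.

\begin{lemma}\label{line}
Suppose that every root of $f$ lies in a conjugate of the disc $D$, and that $D$ contains a root $\gamma$ of the equation of a line. Then $n(D)=1$.
\end{lemma}

\begin{proof}
Write $D=D(\gamma,\theta)$. Since $\deg\gamma\le1$, we may subtract a multiple of $x$ from $y$ so that the line has $\deg y(z)<\deg x(z)$. If $y(z)$ is constant, then $\gamma\in\kk$ and we are done. Otherwise (T5) gives $\gamma^e=cx+(\text{lower terms})$, for some integer $e\ge2$ and $c\in\Q^\times$. If $\theta\ge1/e$, then $0\in D$ and we are done again.

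If $\theta<1/e$, every root satisfies $\phi_j^e=cx+(\text{lower terms})$. With weights $e$ for $x$ and $1$ for $y$, the leading part of $f$ is then $(y^e-cx)^{d/e}$. In the coordinates $(y^e-cx,y)$ the degree of $f$ is less than $d$, a contradiction.
\end{proof}

\begin{proposition}\label{class}
For each root $\phi$ of $f$ there is $\theta_*\le1$, with $\alpha(\theta_*)>0$, that has the following properties.
\begin{itemize}
\item[(i)] $h(\theta)>2\sqrt{\alpha(\theta)}$ for $\theta_*<\theta\le1$.
\item[(ii)] The same holds at $\theta_*$, except in the following \emph{critical case}. We have $f=g^2+A$ with $g,A\in\Q[x,y]$, where $g$ is monic in $y$ of degree $n=d/2$ and $\deg_yA<n$. The disc $D=D(\phi,\theta_*)$ has $n$ conjugates and contains a root $\psi$ of $g$, and
\[
\deg_Dg=1/n,\qquad \deg A(\psi)=h(\theta_*)=2/n.
\]
\item[(iii)] If $f$ is reducible over $\kk$, then $h(\theta)>2\sqrt{\alpha(\theta)}$ for every $\theta<\theta_*$ with $\alpha(\theta)\ge0$.
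\item[(iv)] If $f$ is irreducible over $\kk$, every other root $\phi'$ has $\deg(\phi-\phi')\ge\theta_*$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $m(\theta)$ be the number of roots of $f$ in $D(\phi,\theta)$, with multiplicity, and let $n(\theta)$ be the number of conjugates of this disc. Both are right-continuous step functions. Call $\theta$ \emph{central} if $m(\theta)\ge2$ and $m(\theta)n(\theta)=d$. The second condition says that every root lies in a conjugate of the disc. For central $\theta$, \eqref{avg} gives $h(\theta)=d\alpha(\theta)$.

The central values form an interval with right endpoint $1$. If it were unbounded, $f$ would be a proper power of a monic polynomial over $\kk$, hence of one in $\Q[x,y]$, and so would be composite. Thus the interval is $[\theta_*,1]$. If $f$ is irreducible over $\kk$, then $m(\theta)n(\theta)=d$ always, so $m(\theta)=1$ for $\theta<\theta_*$. This proves (iv).

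In Steps 1--3, write $D=D(\phi,\theta_*)$, $m=m(\theta_*)$, $n=n(\theta_*)$ and $\lambda=n\alpha(\theta_*)$. Thus $\deg_Df=m\lambda$.

\medskip\noindent\emph{Step 1: the approximate root.}
We use the Tschirnhausen iteration of Abhyankar and Moh. Let $Q\in\kk[y]$ be monic of degree $n$ with a root in $D$. It has exactly one root there, and $\deg_DQ=\lambda$. Write
\[
f=Q^m+\sum_{j=1}^mA_jQ^{m-j},\qquad\deg_yA_j<n.
\]
A nonzero $A_j$ has no root in $D$. So the residual polynomials of the summands have distinct degrees and cannot cancel. Hence $\deg_DA_j\le j\lambda$.

It follows that $Q+A_1/m$ has a linear residual polynomial, so it too has a root in $D$. Replacing $Q$ by it lowers $\deg_yA_1$, by the binomial theorem. After finitely many steps we reach $Q=g$ with $A_1=0$. The condition $\deg_y(f-g^m)<d-n$ determines the coefficients of $g$ as polynomials in those of $f$. Hence $g$ and all the $A_j$ lie in $\Q[x,y]$.

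Let $\psi$ be the root of $g$ in $D$. Some $i$ with $2\le i\le m$ has $\deg A_i(\psi)=i\lambda$. Otherwise the residual polynomial of $f$, centred at $\psi$, would be $c\xi^m$. Then all $m$ roots would lie in a smaller disc, contrary to the choice of $\theta_*$. Put
\[
\rho=\deg_x\mathrm{Res}_y(g,A_i)=n\deg A_i(\psi)=in^2\alpha(\theta_*).
\]
This is a nonnegative integer, and
\begin{equation}\label{rho}
d^2\alpha(\theta_*)=m^2\rho/i.
\end{equation}

\medskip\noindent\emph{Step 2: $\rho\ne0$.}
Otherwise $\alpha(D)=\deg_Df=\deg_Dg=0$. The residual polynomials of $f$ and $g$ lie in $\bar\Q[\xi]$, so they satisfy a nonzero polynomial relation $\Phi$ over $\Q$. Then $\deg_D\Phi(f,g)<0$, which by \eqref{avg} forces $\Phi(f,g)=0$. By (T5), $f$ and $g$ are polynomials in a common $u$. Since $\deg_yf>\deg_yg$, this makes $f$ composite, a contradiction.

\medskip\noindent\emph{Step 3: if $\rho=1$, then $i\le m-2$.}
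Here $\deg A_i(\psi)=1/n$, so $\kk(\psi)/\kk$ is totally ramified. Thus $g=0$ is geometrically irreducible with one place at infinity, and $A_i$ has a simple pole there. So $g=0$ is a line with parameter $A_i$. By Lemma \ref{line}, $n=1$ and $m=d$.

Now $g$ is linear, and we may assume $g=y$. Then $A_j\in\Q[x]$ and $\deg A_j\le j/i$. If $i\ge d-1$, then since $d\ge3$ we get $f=B(y)+x(c_1y+c_2)$. If $c_1\ne0$, dividing $B$ by $c_1y+c_2$ shows that $f$ is equivalent to $xy$ plus a constant. If $c_1=0$, then $f$ is a coordinate or is composite. All of these are excluded.

By Steps 2 and 3, the right side of \eqref{rho} exceeds $4$ unless $m=i=\rho=2$, when it equals $4$. This last case is the critical case. Since $h=d\alpha$ on $[\theta_*,1]$, we have proved (i) and (ii).

\medskip\noindent\emph{Step 4: proof of (iii).}
Rename the previous $m,n$ as $m_*,n_*$. Take $\theta<\theta_*$ with $\alpha=\alpha(\theta)\ge0$, and let $D,m,n$ now refer to $\theta$. We have $mn<d$, since otherwise $m=1$ and $n=d$, making $f$ irreducible over $\kk$. By \eqref{avg},
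\[
h(\theta)=mn\alpha+c,\qquad c=\sum_S\deg_DS.
\]
Here $S$ runs, with multiplicity, over the monic irreducible factors of $f$ over $\kk$ that have no root in $D$.

Each $\deg_DS$ is positive by \eqref{avg}. It equals $\deg S(\psi')$ for some $\psi'\in D$ of degree $n$ over $\kk$, so it lies in $\frac1n\Z$. Thus $nc$ is a positive integer, and
\[
h(\theta)^2\ge4mnc\,\alpha\ge4\alpha.
\]
Suppose that equality holds throughout. Then $\alpha>0$, $m=1$, $nc=1$ and $\alpha=1/n^2$. So $f=QS$, where $Q$ is the minimal polynomial of $\phi$, of degree $n$, and $S$ is irreducible.

The central values are then exactly those whose disc contains a root of $S$, so the roots of $S$ have $\theta_\chi=\theta_*$. Write $\deg_yQ=an_*$ and $\deg_yS=bn_*$, with positive integers $a+b=m_*$. By \eqref{avg},
\[
1=nc=ab\,n_*^2\alpha(\theta_*)=ab\rho/i.
\]
Hence $m_*\ge i=ab\rho\ge(m_*-1)\rho$. Step 3 rules out $\rho=1$, so $m_*=2$ and $a=b=1$. Then $\alpha(\theta_*)=1/n^2=\alpha(\theta)$, which contradicts strict monotonicity.
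\end{proof}

\section{The critical case and biased Frobenius traces}

Assume that we are in the critical case of Proposition \ref{class}, and keep its notation.

\begin{lemma}\label{cover}
We have $\Q[x,y]=\Q[g,A,w]$ with $w^2=p(A,g)$, where $p\in\Q[a,t]$ is squarefree. The curve $p=0$ is isomorphic over $\C$ to the affine line. As a polynomial in $a$, $p$ has degree $\kappa\ge2$ and constant leading coefficient.
\end{lemma}

\begin{proof}
Let $(x,y)\in\C^2$ tend to infinity with $g$ bounded. Then $x\to\infty$. Since $\deg_Dg>0$, the number $y$ is within $o(|x|^{\theta_*})$ of a root of $g(x,\cdot)$. Since $A$ has no root in a conjugate of $D$, it follows that $|A|\asymp|x|^{2/n}\to\infty$. So the map $(A,g)$ is proper, and therefore finite.

For $a,t\in\Q$, the polynomial $g-t$ has one root in each conjugate of $D$. Hence $\mathrm{Res}_y(g-t,A-a)$ has degree two in $x$, and the map has degree two. Thus $\Q[x,y]$ is the integral closure of $\Q[g,A]$ in a quadratic extension. This gives $w$ and $p$.

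By (T5), the involution $w\mapsto-w$ is conjugate to a linear map. Its quotient is smooth, so it is a reflection. Its fixed locus is isomorphic to $p=0$, which is therefore an affine line.

If $\kappa=0$, then $p$ is linear in $t$, so $g-c'=cw^2$. Then $w$ has a root in $D$ and has $y$-degree $n/2<n(D)$, which is impossible. So $t$ is a polynomial of degree $\kappa\ge1$ on the line $p=0$. It is a finite map, so the leading coefficient of $p$ in $a$ is constant. If $\kappa=1$, then $\Q[x,y]=\Q[g,w]$. Then $g=0$ is a line, and Lemma \ref{line} gives $n=1$ and $d=2$, a contradiction.
\end{proof}

Multiply $g,A,w$ by constants so that they and $p$ have integer coefficients. Then $f=c_1g^2+c_2A$ with $c_1c_2\ne0$. Let $\Delta(t)\not\equiv0$ be the discriminant of $p$ in $a$, and put
\[
\nu_\ell(t)=\#\{(a,w)\in\F_\ell^2:w^2=p(a,t)\}.
\]
The next lemma plays the role of the Hecke equidistribution input in \cite{WZ}.

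\begin{lemma}\label{bias}
Let $\kappa\ge3$. There are $c_0>0$ and a set $\mathcal L$ of primes of positive natural density with the following property. For each $\ell\in\mathcal L$, at least $c_0\ell$ residues $t$ are \emph{favorable}, meaning that
\[
\ell\nmid\Delta(t)\qquad\text{and}\qquad\nu_\ell(t)\le\ell-c_0\sqrt\ell.
\]
\end{lemma}

\begin{proof}
Let $U$ be the open subset $\Delta\ne0$ of the $t$-line. Over $U$, the equation $w^2=p(a,t)$ defines a family of smooth projective curves of positive genus. Let $\mathcal V$ be the local system formed by their first cohomology groups with $\Q_2$-coefficients. For large $\ell$ and $t\in U(\F_\ell)$, let $\tau_t$ be the Frobenius trace. Then $\nu_\ell(t)=\ell-\tau_t+O(1)$ and $|\tau_t|\le\kappa\sqrt\ell$.

The surface $w^2=p(a,t)$ is an affine plane, so it has $\ell^2$ points for large $\ell$. The $O(1)$ fibres outside $U$ have at most $2\ell$ points each. Therefore
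\begin{equation}\label{first}
\sum_{t\in U(\F_\ell)}\tau_t=O(\ell).
\end{equation}

Let $\mathcal A$ be the algebra of endomorphisms of the geometric monodromy representation of $\mathcal V$. This representation is semisimple \cite{De}, so $\mathcal A$ is semisimple. We claim that $\mathcal A$ is commutative.

Since $t$ is a polynomial of degree $\kappa$ on the line $p=0$, a loop $\gamma$ around $t=\infty$ permutes the $\kappa$ roots of $p(\cdot,t)$ cyclically. The $2$-torsion of the Jacobian is a subquotient of the permutation module on these roots. A subquotient of a cyclic module over a principal ideal domain is cyclic, so the $2$-torsion is a cyclic $\F_2[\gamma]$-module. By Nakayama's lemma, the $2$-adic Tate module is a cyclic $\Z_2[\gamma]$-module. Every endomorphism commuting with $\gamma$ is therefore a polynomial in $\gamma$. This proves the claim.

So $\mathcal A$ is a finite product of finite extensions of $\Q_2$, and it has finitely many $\Q_2$-algebra automorphisms. The action of $\mathrm{Gal}(\bar\Q/\Q)$ on $\mathcal A$ thus factors through a finite Galois extension of $\Q$. Let $\mathcal L$ consist of the sufficiently large primes that split completely in it. By Chebotarev's theorem, $\mathcal L$ has positive density.

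By semisimplicity and the polarization, $H^2_c(U_{\bar\Q},\mathcal V\otimes\mathcal V)\cong\mathcal A(-2)$. By constructibility and base change, for large $\ell$ the compactly supported cohomology in characteristic $\ell$ agrees with that in characteristic zero. The group $H^0_c$ vanishes, and $H^1_c$ has weights at most $3$ \cite{De}. For $\ell\in\mathcal L$, the trace formula gives
\[
\sum_{t\in U(\F_\ell)}\tau_t^2=(\dim\mathcal A)\,\ell^2+O(\ell^{3/2})\gg\ell^2.
\]
Hence $\sum|\tau_t|\gg\ell^{3/2}$. By \eqref{first}, also $\sum\max(\tau_t,0)\gg\ell^{3/2}$. Since $\tau_t\le\kappa\sqrt\ell$, a positive proportion of the $t$ have $\tau_t\gg\sqrt\ell$.
\end{proof}

\begin{proposition}\label{key}
Fix $C\ge1$. Let $R$ be large and $R^{-1/2}\le\delta\le1$. Let $\mathcal T$ be a set of integers $t$ with $|t|\le CR$ and $\Delta(t)\ne0$, and for each of them let $a_t\in[-CR^2,CR^2]$. If $\delta<1$, assume that $p(\cdot,t)$ has a holomorphic square root on $|a-a_t|\le R^2/C$. Then
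\[
\#\{(a,t)\in\Z\times\mathcal T:\ |a-a_t|\le C\delta R^2,\ p(a,t)\text{ is a square}\}\ll\delta R^2\E(R).
\]
\end{proposition}

\begin{proof}
Let $b$ be the leading coefficient of $p$ in $a$. If $\kappa=2$, completing the square gives $v^2-4bw^2=\Delta(t)\ne0$ with $|v|\le R^{O(1)}$. This has $O(R^\eps)$ solutions for each $t$, which suffices. So let $\kappa\ge3$.

\medskip\noindent\emph{Points in one residue class.}
Fix $t$. To each counted $a$, attach an integer $w$ with $w^2=p(a,t)$, using the given square root if $\delta<1$. Let $q$ be squarefree and coprime to $2b\Delta(t)$. We claim that if $q>C_1\delta R$, for a suitable constant $C_1$, then each class of $(a,w)$ modulo $q$ contains $O(\log R)$ of these points. We use the $p$-adic determinant method of \cite{HB}.

Put $J=\lceil\log R\rceil$ and $H=\binom{2J}2$. Take $2J$ points $(a_s,w_s)$ in one class. Let $\mathcal D$ be the determinant of the values at these points of the monomials $a^iw^j$, where $0\le i<J$ and $j\in\{0,1\}$.

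For each prime $\ell\mid q$, the class is a smooth point of the curve modulo $\ell$. So $a$ and $w$ are power series over $\Z_\ell$ in a local parameter with values in $\ell\Z_\ell$. Column operations show that $\ell^{0+1+\dots+(2J-1)}$ divides $\mathcal D$. Hence $q^H\mid\mathcal D$.

On the other hand, since $R^{O(J)}=e^{O(J^2)}$,
\[
|\mathcal D|\le(2J)!\,(2CR^2)^{J(J-1)}R^{O(J)}\le(C_2R)^H.
\]
If $\delta<C^{-2}$, replace each $a_s$ by $a_t+\zeta(a_s-a_t)$, and each $w_s$ by the given square root at that point. The determinant becomes a holomorphic function on $|\zeta|\le1/(C^2\delta)$. It obeys the same bound, and vanishes to order at least $H$ at $\zeta=0$. By Schwarz's lemma we gain a factor $(C^2\delta)^H$ at $\zeta=1$.

In all cases $|\mathcal D|\le(C_1\delta R)^H<q^H$, with $C_1=C^2C_2$. So $\mathcal D=0$. It follows that all the points of the class satisfy one nontrivial relation $P_0(a)+P_1(a)w=0$ with $\deg P_i<J$. Since $p(\cdot,t)$ is not a square, the polynomial $P_0^2-p(\cdot,t)P_1^2$ is nonzero. It has $O(J)$ roots, which proves the claim.

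\medskip\noindent\emph{Choice of the modulus.}
Let $Y=\frac1{10}\log R$ and $\mathcal P=\mathcal L\cap[Y/2,Y]$. The product of the primes in $\mathcal P$ is at most $R^{1/4}$. Let $q_1(t)$ be the product of those $\ell\in\mathcal P$ for which $t$ is favorable, and put $Z=C_1\delta R/q_1(t)\ge R^{1/4}$. Choose a prime $q_2\in(Z,2Z]$ not dividing $2b\Delta(t)$. This is possible because $\Delta(t)$ has $O(1)$ prime factors that large.

Apply the claim with $q=q_1(t)q_2$. By the Chinese remainder theorem, the number of classes on the curve is
\[
\nu_{q_2}(t)\prod_{\ell\mid q_1(t)}\nu_\ell(t)\ll\delta R\prod_{\ell\mid q_1(t)}\Bigl(1-\frac{c_0}{\sqrt\ell}\Bigr).
\]
The last product is periodic in $t$, with period at most $R^{1/4}$. Summing over $t$, and using the Chinese remainder theorem again, we bound the total count by
\[
O\biggl(\delta R^2\log R\prod_{\ell\in\mathcal P}\Bigl(1-\frac{c_0^2}{\sqrt\ell}\Bigr)\biggr).
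\]
Finally $\sum_{\ell\in\mathcal P}\ell^{-1/2}\gg\sqrt Y/\log Y$, so this is $O(\delta R^2\E(R))$.
\end{proof}

\begin{proposition}\label{crit}
For small fixed $\eta>0$, the points of type $(\phi,\theta)$ with $|\theta-\theta_*|\le\eta$ give $O(X\E(X))$ values of $f$ in $[-X,X]$, outside finitely many fixed sections.
\end{proposition}

\begin{proof}
Choose $\eta$ so that $D(\phi,\theta_*+2\eta)$ still has $n$ conjugates. This disc then contains no root of $A$, and no root of $g$ other than $\psi$. For large real $x_0$, consider the complex region
\[
|x-x_0|\le x_0/2,\qquad |y-\psi(x)|\le x_0^{\theta_*+2\eta}.
\]
Factoring $A$ and $g$ gives, uniformly on this region,
\begin{equation}\label{local}
A=(c_3+o(1))x^{2/n},\qquad g=(c_4+o(1))x^{1/n-\theta_*}(y-\psi(x)),
\end{equation}
with $c_3c_4\ne0$. Each point $(x_0,y_0)$ that we count lies in its own region.

It suffices to count the pairs $(a,t)=(A,g)$, for which $p(a,t)$ is a square. The finitely many curves $g=t$ with $\Delta(t)=0$ are covered by Lemma \ref{curves}.

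If $x_0^{1/n}\le X^{1/2}$, then $a\ll X$ and $t\ll X^{1/2}$. Apply Proposition \ref{key} with $R=X^{1/2}$, $\delta=1$ and $a_t=0$.

Otherwise $R\le x_0^{1/n}<2R$ for some $R=2^jX^{1/2}$ with $j\ge0$. Then $a\ll R^2$ and $t\ll R$. Since $h(\theta_*)=2/n$, \eqref{size} gives $X\ge R^{3/2}$ if $\eta$ is small. So there are $O(\log X)$ values of $R$, and $\delta=X/R^2$ lies in $[R^{-1/2},1]$.

For each $t$ that occurs, fix one such point $(x_0,y_0)$ and put $a_t=A(x_0,y_0)$. The other values $a$ for this $t$ satisfy $a-a_t\ll X=\delta R^2$. By \eqref{local} and Rouch\'e's theorem, for each $x$ the equation $g(x,y)=t$ has a unique solution $y_t(x)$ in the region. It is holomorphic in $x$, and $y_t(x_0)=y_0$. By \eqref{local} and Rouch\'e's theorem again, $x\mapsto A(x,y_t(x))$ has a holomorphic inverse on a disc of radius $\gg R^2$ about $a_t$. Composing $w(x,y_t(x))$ with this inverse gives a holomorphic square root of $p(\cdot,t)$.

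Proposition \ref{key} now gives $O(X\E(X))$ pairs for each $R$. The factor $\log X$ is absorbed by decreasing the constant in $\E$.
\end{proof}

\section{The counting theorem and the proof of Theorem \ref{A}}

\begin{lemma}\label{reduce}
Let $f$ be regular on $\Omega$ and bounded below on $\Omega\cap\Z^2$. Then $f$ satisfies (a), or (b), or
\begin{itemize}
\item[(c$'$)] $f$ is irreducible at infinity and its leading form is $cL^m$, where $L$ is irreducible of degree $r\ge3$ and $m\ge2$.
\end{itemize}
\end{lemma}

\begin{proof}
If (b) fails, then $f$ is irreducible at infinity, so its leading form is $cL^m$ with $L$ irreducible over $\Q$. If $m$ is even, (c) implies (c$'$). It remains to show that odd $m$ implies (a).

The form $cL^m$ is nonnegative on $\Omega$, and the real zeros of $L$ are simple. So $L$ has no nontrivial zero in the interior of $\Omega$. If it has none on the boundary either, (a) holds. Otherwise $\Omega$ is the quadrant and we may take $L=y$. Then $d=m$ is odd, $c>0$, and $f/c$ is monic in $y$ and irreducible over $\kk$. Its roots have a common degree $\theta<1$. If $\theta\le0$, then $f\in\Q[y]$ and (a) holds.

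If $\theta>0$, let $c_jx^\theta$ be the leading terms of the roots. Far out in the quadrant,
\[
f=c\prod_j(y-c_jx^\theta)+o\bigl((y+x^\theta)^d\bigr).
\]
Since $G$ is transitive on the roots, the distinct $c_j$ all occur equally often, hence an odd number of times. A positive real $c_j$ would make the product change sign. As $y/x^\theta$ can approach any positive number along lattice points, $f$ would be unbounded below on $\N^2$. So the product is $\gg(y+x^\theta)^d$, and (a) holds.
\end{proof}

\begin{theorem}\label{count}
Let $f$ be regular on $\Omega$ and bounded below on $\Omega\cap\Z^2$. Suppose that $f$ is neither composite nor equivalent to a polynomial of degree at most two. For each large $X$ there are $O(X^{1/2})$ sections of degree $O(1)$ such that the points of $\Omega\cap\Z^2$ outside them give $O(X\E(X))$ values of $f$ in $[-X,X]$.
\end{theorem}

\begin{proof}
We treat the three cases of Lemma \ref{reduce}. An automorphism over $\Q$ maps $\Z^2$ into $\frac1M\Z^2$ for some $M$. After a dilation, the points we count are therefore still integer points. In cases (a) and (b) we use coordinates in which $f$ is normalized and of minimal degree, and we write $\Omega$ for the transformed region. In case (c$'$) we make only a linear change. Fix a root $\phi$.

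\medskip\noindent\emph{Case (b).}
After subtracting a constant, $f$ is reducible over $\kk$. By Proposition \ref{class}(iii), $h>0$ at the zero of $\alpha$. So there is $\theta_0$ with $\alpha(\theta_0)<0<h(\theta_0)$. By Lemma \ref{aux}(i) and \eqref{upper}, the points with $\theta\le\theta_0$ and $x$ large satisfy $P=0$ for a fixed $P\ne0$. Lemma \ref{curves} applies to them. The range $[\theta_0,1]$ is covered by Propositions \ref{sub} and \ref{class}, together with Proposition \ref{crit} in the critical case.

\medskip\noindent\emph{Case (a).}
Add a constant so that $f$ has no zero in $\Omega$. By case (b), we may assume that $f$ is irreducible over $\kk$. The same three propositions cover $\theta\ge\theta_*-\eta$ for some $\eta>0$. We show that no point of $\Omega$ with $x$ large has $\theta<\theta_*-\eta$.

If $\phi$ has a nonreal coefficient, then $\bar\phi$ is another root. Proposition \ref{class}(iv) gives $|y-\phi(x)|\ge|\mathrm{Im}\,\phi(x)|\gg x^{\theta_*}$, as required.

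If $\phi$ is real, then $(x,\phi(x))\notin\Omega$. So $\Omega$ is the transformed quadrant, and the segment from $(x,y)$ to $(x,\phi(x))$ meets the image of an axis, which is a line. Suppose this happens with $\theta<\theta_*-\eta$ for arbitrarily large $x$. Then the equation of one of these two lines has a root in $D(\phi,\theta_*-\eta)$. This disc has $d$ conjugates, which contain all the roots of $f$. That contradicts Lemma \ref{line}.

\medskip\noindent\emph{Case (c$'$).}
Here $d=rm\ge6$, and $h=d\alpha$ everywhere by \eqref{avg}. Choose $\theta_0$ with $\alpha(\theta_0)=1/8$. Since $1/8>4/d^2$, Proposition \ref{sub} covers $[\theta_0,1]$.

Let $D=D(\phi,\theta_0)$, let $\mu$ be the coefficient of $x$ in $\phi$, and put $K=\Q(\mu)$. Let $Q\in K((1/x))[y]$ be the product of $y-\phi_j$ over the $m$ roots with this coefficient. Each other root contributes $1$ to $h(\theta_0)$, so
\[
\frac{\deg_DQ}m=\frac{d/8-(d-m)}m=1-\frac{7r}8<-\frac54.
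\]
Take the basis $(P_j)$ of Lemma \ref{aux}(iii). By \eqref{upper}, the points with $\theta\le\theta_0$ satisfy $\prod_j|P_j(x,y)|\ll x^{-\eps}$ for some $\eps>0$. Apply (T4) to the vector of monomials of degree at most $N$ in $x,y$. It shows that these points lie on finitely many curves, and Lemma \ref{curves} applies.
\end{proof}

A noncomposite polynomial of degree at most two is either a coordinate or, after a translation, a nondegenerate quadratic form plus a constant.

\begin{proof}[Proof of Theorem \ref{A}]
A section that contains a lattice point contains lattice points for all $z$ in a two-sided arithmetic progression. This is impossible, since $f$ is bounded below on $\Z^2$. So Theorem \ref{count} gives $R_f(X)\ll X\E(X)$ whenever it applies. Composite polynomials satisfy the same bound.

There remain the polynomials equivalent to $x$ or to a nondegenerate quadratic form plus a constant. The image of $\Z^2$ under an automorphism over $\Q$ is contained in a rational lattice. It also contains a coset of a lattice, because the inverse has bounded denominators. Boundedness below therefore forces a positive definite form, and (T6) finishes the proof.
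\end{proof}

\section{Proof of Theorem \ref{B}}

Let $f$ be a packing polynomial that is regular on the quadrant. It is not composite. The first lemma extends an argument from the quadratic case; compare Vsemirnov's proof in \cite{Na}.

\begin{lemma}\label{ap}
Each section of $f$ contains only finitely many points of $\N^2$.
\end{lemma}

\begin{proof}
Otherwise $x(z),y(z)\ge0$ for all large $z$. Let $P_0\in\N^2$ be on the section, with parameter $z_0$. For some $q$, every large integer $z\equiv z_0\pmod q$ is then the value of $f$ at a point of $\N^2$ on the section. But $f(P)\equiv z_0\pmod q$ for all $P\in\N^2$ congruent to $P_0$ modulo a suitable multiple of $q$. Infinitely many such $P$ lie off the section. This contradicts injectivity.
\end{proof}

\subsection*{Step 1: $f$ is equivalent to a polynomial of degree at most two}

Suppose not. Since $f$ takes every value in $\N$, it suffices for a contradiction to show that the sections in Theorem \ref{count} contain $o(X)$ points of $\N^2$ with $f\le X$. Normalize $f$.

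On a section we have $\deg y(z)\le\deg x(z)=N$, since otherwise $f(x(z),y(z))$ would have degree at least $d$. Here $N=O(1)$. The equation $u$ of the section is a coordinate by (T5), and we take it monic in $y$ of degree $N$. A root $\gamma$ of $u$ has $\deg f(\gamma)=1/N$. Choose a root $\phi$ of $f$ that minimizes $\theta=\deg(\gamma-\phi)$, and let $D=D(\phi,\theta)$. Then $\gamma\in D$ and $\deg_Df=\deg f(\gamma)=1/N$.

Suppose first that $\alpha(D)<0$. The denominator of $\theta$ is bounded, so $D$ lies in one of finitely many fixed discs with $\alpha<0$. The polynomial $P$ of Lemma \ref{aux}(i) for that disc has $\deg P(\gamma)<0$. So the polynomial $P(x(z),y(z))$ is zero. Only finitely many sections arise in this way, and Lemma \ref{ap} handles them.

Suppose now that some section has $\alpha(D)\ge0$. Then $\deg_Du\ge0$ by \eqref{avg}. For each $c\in\Q$, the residual polynomial of $u-c$ is therefore nonconstant, so $u-c$ has a root $\gamma_c\in D$. Thus $\deg f(\gamma_c)\le1/N$, which means that $f$ has degree at most one on the line $u=c$. If $\Q[x,y]=\Q[u,w]$, it follows that
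\[
f=B_1(u)w+B_0(u).
\]
Here $\deg B_1\ge2$, since otherwise $f$ is composite or equivalent to a polynomial of degree at most two.

At most one section of this $f$ has $u(z)$ nonconstant. Indeed, if $b$ is a root of $B_1$, then $u(z)-b$ divides $z-B_0(b)$, so $u(z)$ is linear. Then $z$ is a linear polynomial in $u$ congruent to $B_0$ modulo $B_1$, and this determines the section.

The other sections containing lattice points have the form $u=c$, with $c\in\frac1M\Z$ and $B_1(c)\ne0$. Each has $O(1+X/|B_1(c)|)$ lattice points with $|f|\le X$. Use this bound for $|c|>U$, and Lemma \ref{ap} for $|c|\le U$. The $O(X^{1/2})$ sections then contribute $O(X^{1/2}+X/U)+O_U(1)$ points. Since $U$ is arbitrary, this is $o(X)$.

\subsection*{Step 2: $f$ is a coordinate}

Otherwise $f$ is equivalent to a nondegenerate quadratic form plus a constant. By (T6), the form is reducible. So $f=uw+c$ with $\Q[u,w]=\Q[x,y]$. Choose $M$ such that $Mu,Mw\in\Z[x,y]$ and $Mc\in\Z$.

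Write $M^2(n-c)=e(bn+b')$, with $b>0$ and $b,b'$ coprime. By Dirichlet's theorem, $bn+b'$ is prime for infinitely many $n\in\N$. At the point representing such an $n$, one of $Mu,Mw$ divides $e$. So $u$ or $w$ takes a fixed nonzero value at infinitely many points of $\N^2$. These points lie on a section, contrary to Lemma \ref{ap}.

\subsection*{Step 3: $f$ is quadratic}

We work in the original coordinates. Write $\Q[x,y]=\Q[f,w]$ with $w\in\Z[x,y]$. By injectivity and Lemma \ref{ap}, the polynomials $f(z,0)$ and $f(0,z)$ have degree at least two. Their leading coefficients are positive.

For large $n\in\N$, the curve $f=n$ is parametrized by $w$. It meets the boundary of the quadrant transversally in exactly two points. Let $\beta(n)$ be the value of $w$ at the point on the $x$-axis, and $\gamma(n)$ its value at the point on the $y$-axis. Both are convergent Puiseux series in $1/n$.

The curve contains a lattice point. So it contains lattice points for all $w$ in an arithmetic progression, whose difference can be taken independent of $n$. At most one of them lies in the quadrant. Hence the part of the curve in the quadrant is the interval between $\beta(n)$ and $\gamma(n)$, and this interval has bounded length. Thus $\beta(n)-\gamma(n)$ tends to a limit, namely the difference of the constant terms.

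Suppose that the limit is zero. The interval contains an integer $w_n$, so $w_n=\beta(n)+o(1)$. A sufficiently high finite difference of $\beta$ tends to zero. The same difference of the integers $w_n$ then vanishes for large $n$, so $w_n=\pi(n)$ for some $\pi\in\Q[t]$. The polynomial $w(z,0)-\pi(f(z,0))$ tends to zero along a sequence $z\to\infty$, so it is zero. This gives
\[
\Q[z]=\Q[f(z,0),w(z,0)]=\Q[f(z,0)],
\]
which is false because $\deg f(z,0)\ge2$.

So the constant terms of $\beta$ and $\gamma$ differ. As a polynomial in $f$ and $w$, the function $x$ is an irreducible equation of the $y$-axis. On the curve $f=n$ it is therefore
\[
x=c\prod_j(w-\gamma_j(n)),
\]
where $c$ is a constant and the $\gamma_j(n)$ are the values of $w(0,z)$ at the complex roots of $f(0,z)=n$. The series $\gamma_j$ are obtained from $\gamma$ by multiplying a root of $n$ by roots of unity. They all have the constant term of $\gamma$, so $|\beta(n)-\gamma_j(n)|\gg1$.

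The point of $\N^2$ with $f=n$ has $w=\beta(n)+O(1)$. Hence
\[
x\ll\prod_j|\beta(n)-\gamma_j(n)|\ll n^{1/2},
\]
because $|c|$ times the product is the positive solution of $f(z,0)=n$. In the same way, $y\ll n^{1/2}$.

Thus, for large integers $X$, the $X$ points of $\N^2$ with $f<X$ lie in a square $[0,CX^{1/2}]^2$. If $\deg f\ge3$, only $o(X)$ lattice points of this square have $|f|<X$, since the leading form vanishes on a set of measure zero. So $f$ is quadratic. By the theorem of Fueter and P\'olya, it is one of Cantor's polynomials.

Finally, every polynomial of odd degree satisfies (c), and is therefore regular. This completes the proof of Theorem \ref{B}.\qed

\end{document}
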